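\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{LabeledProof}[1]{\medskip\noindent{\bf Proof of #1: }}{\qed\medskip}

\newcommand{\Opt}{\mbox{\sc Opt}}
\newcommand{\Walk}{\mbox{\sc Walk}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\BfPara}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}

\title{On Universal Steiner Trees in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A universal Steiner tree (UST) is one spanning tree that connects every
terminal set to a root at nearly optimal cost. Busch, Dutta,
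Radhakrishnan, Rajaraman and Srinivasagopalan constructed USTs of stretch
$2^{O(\sqrt{\log n})}$ in undirected graphs, and the bound was later
improved to $O(\log^7 n)$. We remove the hypothesis that the graph is
undirected.

In an undirected graph, the optimal Steiner cost is within a factor of two
of the cost of visiting the terminals by walks that end at the root. We
show that every weighted \emph{directed} graph in which all vertices reach
the root has a spanning arborescence that is within
$O(\log^5 n/\log\log n)$ of this walk cost for all terminal sets at once.
The algorithm runs in nearly linear time for polynomially bounded lengths,
and it preserves all distances to the root up to a constant factor. We
prove a lower bound of $\Omega(\log^2 n)$ for the same problem. If the
comparison is instead with the optimal directed Steiner tree, we show that
the best possible stretch lies between $\Omega(\sqrt n)$ and
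$O(\sqrt{n\log n})$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper concerns universal Steiner trees in directed graphs. The input
is a weighted digraph $G$ with a root $r$. We must choose one outgoing arc
at each vertex other than $r$, so that the chosen arcs lead every vertex to
$r$. A set $X$ of terminals is revealed afterwards, and we pay once for each
arc that some terminal uses. The aim is to make a choice that is good for
every $X$.

For undirected graphs this is the universal Steiner tree (UST) problem. Its
quality measure, the \emph{stretch}, is the worst ratio between the amount
paid and the cost of an optimal Steiner tree for $X\cup\{r\}$. The main
theorem of Busch et al.~\cite{BDRRS} gives stretch $2^{O(\sqrt{\log n})}$
in every $n$-vertex undirected graph. The best published bound known to us
is $O(\log^7 n)$, due to Busch, Chen, Filtser, Hathcock, Hershkowitz and
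Rajaraman~\cite{BCFHHR}. Both results are derived from hierarchies of
partitions into clusters of small diameter. This tool has no evident
counterpart in general digraphs: in an acyclic graph, every cluster with
two vertices has infinite diameter.

The undirected optimum can be described in two ways that agree up to a
factor of two. It is the cost of the cheapest \emph{tree} connecting $X$ to
$r$, or that of the cheapest \emph{walks} that visit $X$ and end at $r$. In
digraphs these quantities can be far apart, so the UST problem has two
directed generalizations. We call the resulting measures \emph{Steiner
stretch} and \emph{walk stretch}. We show that the best Steiner stretch is
about $\sqrt n$, while the best walk stretch is polylogarithmic.

\BfPara{Motivation} An arborescence is a routing table with one entry per
node, and link costs in a network need not be symmetric. Suppose that some
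nodes have data to aggregate at a sink. Small walk stretch means that a
table fixed in advance does almost as well as any team of collectors who
know where the data is and plan their trips accordingly. In particular, it
competes with the optimal asymmetric traveling salesman tour of
$X\cup\{r\}$. There is also a purely structural reading. Small walk stretch
says that along \emph{every} path $P$ to the root, the routes of the
vertices of $P$ merge so quickly that their union is not much longer
than~$P$.

\subsection{Our results and techniques}
\label{sec:results}

Our main result extends the UST theorem for general graphs to all digraphs.
\begin{itemize}
\item {\bf UST for directed graphs:} Every digraph has a spanning
arborescence of walk stretch $O(\log^5 n/\log\log n)$, provided that all
vertices reach the root. The route of each vertex is at most $14$ times as
long as a shortest path. If arc lengths lie in $[1,W]$, such an
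arborescence is found with high probability by $O(\log (nW))$ runs of
Dijkstra's algorithm. (Section~\ref{sec:upper})
\end{itemize}
We know of no earlier polylogarithmic bound for digraphs, even when the
routes are not required to form a tree. For undirected graphs the result
improves the stretch of~\cite{BDRRS,BCFHHR}, and it takes nearly linear
time when $W$ is polynomial in $n$.

The algorithm builds no partition hierarchy. It maintains an arborescence
and revises it once per distance scale, from coarse scales to fine ones. In
a revision, each vertex draws a random value and advertises it along its
current route. Each vertex then heads for the route with the best value net
of distance. Along a revised route this net value never decreases. Hence
the total length of the detours on a route is at most the range of the
random values, however long the route is.

A short arc in a digraph may lead to a much worse position, with no way
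back. A later revision could therefore undo an earlier one at little cost.
To prevent this, each revision passes a fraction of its reduced arc lengths
on to the next. Reduced lengths telescope along a walk to the root, so this
at most doubles the length of the walk with which we compete. Given such a
walk $P$, we find a set of arcs on routes that nearly win at some vertex of
$P$. We show that this set is light, and that every initial segment of a
route from $P$ contains a fair share of it.

Two logarithmic factors are necessary.
\begin{itemize}
\item {\bf Lower bound:} In some acyclic digraphs, every arborescence has
walk stretch $\Omega(\log^2 n)$. This holds even if each vertex may choose
its path to the root independently of the others.
(Section~\ref{sec:lower})
\end{itemize}
The vertices of these graphs are sets of nodes of a ternary tree. An
adversary repeatedly deletes the node through which the current set is
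routed. It keeps the graph small by using only sets that have $O(\log n)$
ancestors in total.

For the other generalization we determine the answer up to a factor
$O(\sqrt{\log n})$.
\begin{itemize}
\item {\bf Competing with directed Steiner trees:} Steiner stretch
$O(\sqrt{n\log n})$ is always achievable, and $\Omega(\sqrt n)$ is
sometimes necessary. The upper bound is an existence result, and we do not
give a polynomial-time algorithm for it. (Section~\ref{sec:steiner})
\end{itemize}

\subsection{Related work}

Universal approximation for Steiner tree and set cover was introduced by
Jia, Lin, Noubir, Rajaraman and Sundaram~\cite{JLNRS}. For symmetric
metrics, where the tree may join any two points, Gupta, Hajiaghayi and
R\"acke~\cite{GHR} obtained stretch $O(\log^2 n)$. The spanning tree bound
of~\cite{BCFHHR} combines the reduction of~\cite{BDRRS} with better cluster
aggregation and with Filtser's strong sparse partitions~\cite{Filtser}. For
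universal weighted set cover, Jia et al.\ proved bounds of
$O(\sqrt{n\log n})$ and $\Omega(\sqrt n)$. Set cover is the two-level case
of directed Steiner tree. Section~\ref{sec:steiner} shows that the same
bounds hold for digraphs of any depth, with $n$ the number of vertices. Its
lower bound is a set cover instance in the spirit of theirs, and its use of
a square root is suggested by their greedy rule.

The closest work on digraphs that we know is that of Chen, Hathcock,
Hershkowitz and Ravi~\cite{CHHR}. They merge $k$ given paths to a root into
an arborescence in which each route changes paths $O(\log k)$ times. Their
guarantee concerns individual routes, and it does not bound the cost of a
union of routes.

Several of our ingredients are known. Exponentially shifted shortest paths
are due to Miller, Peng and Xu~\cite{MPX}. Our bound on the number of near
winners (Lemma~\ref{lem:ties}) is the argument of Miller, Peng, Vladu and
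Xu~\cite{MPVX}, which also underlies~\cite{Filtser,BCFHHR}. Giving priority
to paths of high rank appears in the split and join algorithm
of~\cite{BDRRS}. Reduced lengths are used in the cone and petal
decompositions for low-stretch spanning trees~\cite{EEST,AN}. That line of
work recently reached the optimal expected stretch
$O(\log n)$~\cite{Haj}. It controls each pair of vertices in expectation,
whereas we need one tree for all terminal sets.

\section{Definitions and notations}
\label{sec:defn}

Let $G=(V,E,w)$ be a digraph with $n\ge 3$ vertices and $m$ arcs, without
loops or parallel arcs. Arc lengths are positive and are scaled to lie in
$[1,W]$. Every vertex has a path to the root $r$. For a function $c$ on
arcs and a set or walk $Q$, we write $c(Q)$ for the sum of $c$ over the
arcs of $Q$, counted with multiplicity. Running times assume unit-cost real
arithmetic and sampling of exponential variables.

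\BfPara{Arborescences} An \emph{arborescence} $T$ is an acyclic set of arcs
with exactly one arc leaving each vertex other than $r$, and none leaving
$r$. The \emph{route} of $x$ in $T$ is the path from $x$ to $r$ in $T$. For
$X\subseteq V$, let $T_X$ be the union of the routes of the vertices of
$X$.

\BfPara{Stretch} A \emph{terminal set} is a nonempty subset $X$ of
$V\setminus\{r\}$. Let $\Opt(X)$ be the least length of a set of arcs that
contains a path from each vertex of $X$ to $r$. Let $\Walk(X)$ be the least
total length of a family of walks that all end at $r$ and together visit
$X$.

\begin{definition}[Stretch of an arborescence]
The \emph{walk stretch} of $T$ is $\max_X w(T_X)/\Walk(X)$, and its
\emph{Steiner stretch} is $\max_X w(T_X)/\Opt(X)$. Both maxima are over
all terminal sets.
\end{definition}

We view an undirected graph as a digraph with two opposite arcs per edge.
Arborescences are then spanning trees, and Steiner stretch is the stretch
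of~\cite{BDRRS}. Walking around an optimal Steiner tree shows that in this
case
\begin{equation}
\label{eq:undirected}
\Opt(X)\le \Walk(X)\le 2\,\Opt(X).
\end{equation}

\section{Universal Steiner trees for directed graphs}
\label{sec:upper}

In this section we describe the algorithm and state the lemmas that make up
its analysis. The proofs are in Section~\ref{proofs:upper}.

\begin{theorem}
\label{thm:main}
Algorithm~\ref{alg:main} runs in time $O((m+n\log n)\log(nW))$ and returns
an arborescence $T$. Every route in $T$ is at most $14$ times as long as a
shortest path from its first vertex to $r$. With probability $1-O(1/n)$,
the walk stretch of $T$ is $O(\log^5 n/\log\log n)$.
\end{theorem}

By~\eqref{eq:undirected}, the theorem has the following special case.

\begin{corollary}
For any connected undirected graph, a UST of stretch
$O(\log^5 n/\log\log n)$ can be computed with probability $1-O(1/n)$ in
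time $O((m+n\log n)\log(nW))$.
\end{corollary}

\subsection{The algorithm}

We use the parameters
\[
\Lambda=\lceil 30\ln n\rceil,\qquad \gamma=8\Lambda,\qquad
\rho_j=\gamma^j/3,\qquad t_j=\rho_j/\Lambda .
\]
Note that $t_{j+1}=8\rho_j$. Let $J$ be the least integer with
$t_{J-1}\ge n^2W$. Stage $j$ of the algorithm turns an arborescence
$A_{j+1}$ into an arborescence $A_j$. It works with arc lengths $a_j$,
computes a \emph{level} $f_j(x)$ for each vertex $x$, and records the
\emph{reduced lengths} $b_j$. We write $d_j$ for distance in $G$ under
$a_j$.

\begin{algorithm}[ht]
\caption{UST for directed graphs}
\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE A digraph $G=(V,E,w)$ and a root $r$.
\ENSURE An arborescence $T$.
\STATE Let $A_J$ be any arborescence, and set $a_J=b_J=w$.
\FOR{$j=J-1$ down to $0$}
\STATE Set $a_j=w+(a_{j+1}+b_{j+1})/4$.
\STATE Set $\xi_j(r)=\rho_j$. For each $y\ne r$, draw an independent
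exponential variable of mean $t_j$, and let $\xi_j(y)$ be the minimum of
this variable and $\rho_j/2$.
\STATE For each $y$, let $R_j(y)$ denote the route of $y$ in $A_{j+1}$. For
each $v$, set $\rank_j(v)=\max\{\xi_j(y): v \mbox{ lies on } R_j(y)\}$.
\STATE For each $x$, set $f_j(x)=\max_{v}\,(\rank_j(v)-d_j(x,v))$.
\STATE Let $K_j$ be the set of arcs $(u,v)\in A_{j+1}$ with
$f_j(u)=\rank_j(u)$.
\STATE \label{line:choose} Let $A_j$ consist of $K_j$ and, for each $u$
with $f_j(u)>\rank_j(u)$, one arc $(u,v)$ with $f_j(v)=f_j(u)+a_j(u,v)$.
\STATE For each arc $(u,v)$, set $b_j(u,v)=a_j(u,v)+f_j(u)-f_j(v)$.
\ENDFOR
\STATE Return $T=A_0$.
\end{algorithmic}
\end{algorithm}

We say that the arcs of $K_j$ are \emph{kept} at stage $j$. Thus
$K_j\subseteq A_j\cap A_{j+1}$. An arc chosen in line~\ref{line:choose} for
a vertex with $f_j(u)>\rank_j(u)$ does not count as kept, even if it
happens to lie in $A_{j+1}$.

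\subsection{The analysis}

Only Lemma~\ref{lem:ties} below is probabilistic. All the other lemmas hold
for every outcome of the random choices. We begin with the properties of a
single stage.

\begin{lemma}
\label{lem:basic}
For $0\le j<J$, stage $j$ is well defined, $A_j$ is an arborescence, and
the following hold.
\begin{enumerate}
\item[(a)] $0\le f_j\le\rho_j=f_j(r)$, $\;b_j\ge0$, $\;a_j\ge w$, and
$a_{j+1}+b_{j+1}\le 4a_j$.
\item[(b)] $f_j$ does not decrease along arcs of $A_j$, so $b_j\le a_j$ on
$A_j$. Moreover, $b_j=0$ on $A_j\setminus K_j$.
\item[(c)] Every walk $P$ that ends at $r$ has
$b_j(P)\le a_j(P)\le 2w(P)$.
\end{enumerate}
\end{lemma}

\BfPara{Routes in the final arborescence} The next lemma says that later
stages disturb stage $j$ very little. Its bounds do not depend on the
length of the path.

\begin{lemma}
\label{lem:drift}
For every directed path $Q$ in $T$ and every $0\le j<J$,
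\[
b_j(Q\setminus K_j)\le t_j\qquad\mbox{and}\qquad
a_j(Q\setminus K_j)\le 2\rho_j .
\]
\end{lemma}

Since the root has a much larger value than any other vertex, it dominates
all stages that are coarse compared with the distance to it.

\begin{lemma}
\label{lem:top}
Let $x\neq r$ be at distance $\delta$ from $r$ under $w$, and let $Q$ be
its route in $T$. Then $Q\cap K_j=\emptyset$ for every $j<J$ with
$t_j\ge\delta$. Moreover, $w(Q)\le14\delta$.
\end{lemma}

\BfPara{Near winners} The level can be written as
$f_j(x)=\max_y\,(\xi_j(y)-d_j(x,R_j(y)))$, where the distance to a route is
the distance to its nearest vertex. Define
\[
\gap_j(x,y)=f_j(x)-\xi_j(y)+d_j(x,R_j(y)),\qquad
N_j(x)=\{y:\gap_j(x,y)\le 3t_j\}.
\]
Call stage $j$ \emph{relevant} if $w(e)/(3\Lambda\gamma n)\le t_j\le
n^2w(e)$ for some arc $e$.

\begin{lemma}
\label{lem:ties}
There is $\tau=O(\log n)$ such that, with probability $1-O(1/n)$, we have
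$|N_j(x)|\le\tau$ for all vertices $x$ and all relevant stages $j$.
\end{lemma}

\BfPara{The charging scheme} Fix a walk $P$ that ends at $r$ and has
between $1$ and $n^2$ arcs. Let $\ell=w(P)$, and let $k^*$ be the least
index with $t_{k^*}\ge\ell$. Then $1\le k^*\le J-1$. For $0\le k<k^*$
define
\[
Z_k=\{(u,v)\in K_k\setminus K_{k+1}:\ \mbox{some walk $Q$ from a vertex of
$P$ to $u$ has } b_k(Q)\le 2t_k\}.
\]
Give each $e\in Z_k$ the \emph{credit} $\mu_k(e)=\min\{a_{k+1}(e),t_k\}$.
The first of the following two lemmas bounds the total credit. The second
shows that every initial segment of a route from $P$ collects credit in
proportion to its length.

\begin{lemma}
\label{lem:supply}
If $k<k^*$ and $|N_k(x)|\le\tau$ for all $x$, then
$\mu_k(Z_k)\le 51\Lambda\tau\ell$.
\end{lemma}

\begin{lemma}
\label{lem:demand}
Let $Q$ be a directed path in $T$ that starts at a vertex of $P$ and has at
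least one arc. Let $j\ge0$ satisfy $3\rho_j\le w(Q)<3\rho_{j+1}$. Then
$j<k^*$ and
\[
w(Q)\le 6\Lambda\gamma\sum_{k=j}^{k^*-1}\mu_k(Q\cap Z_k).
\]
\end{lemma}

\section{A lower bound on walk stretch}
\label{sec:lower}

The lower bound applies to any system of paths to the root, and in
particular to the routes of an arborescence.

\begin{theorem}
\label{thm:lower}
For every large $n$ there is an acyclic digraph on $n$ vertices with the
following property. However a path to the root is chosen for each vertex,
there is a terminal set $X$ such that the union of the paths chosen for $X$
has length $\Omega(\log^2 n)\cdot\Walk(X)$.
\end{theorem}

\BfPara{Construction} Let $\Gamma$ be the complete ternary tree of depth
$d\ge4$, with its nodes ordered from left to right at each depth. A node
counts as its own ancestor and descendant. For a set $S$ of nodes, let
$\spn(S)$ be the set of all their ancestors. A \emph{state} is a nonempty
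set $S$ of nodes of equal depth with $|\spn(S)|\le 6d$.

The vertices of the digraph $G_d$ are the states and a root $r$. For
distinct states $S$ and $S'$, there is an arc $(S,S')$ of length $1$
whenever each node of $S'$ descends from a node of $S$. For each leaf $z$
of $\Gamma$, there is an \emph{exit} arc $(\{z\},r)$ of length
$M=(d+1)^2$. The theorem follows from the next two lemmas, which are proved
in Section~\ref{proofs:lower}.

\begin{lemma}
\label{lem:size}
The graph $G_d$ is acyclic, it has at most $2^{18d}+1$ vertices, and each
of them reaches $r$.
\end{lemma}

\begin{lemma}
\label{lem:adversary}
Choose any path to $r$ for each state. Then some path $P$ to $r$ has length
at most $2M$, while the paths chosen for the states on $P$ use at least
$d\,(d-\lceil\log_3 d\rceil)$ distinct exit arcs.
\end{lemma}

\section{Competing with directed Steiner trees}
\label{sec:steiner}

For an arborescence $T$ and an arc $e$, let the \emph{load} $\lambda_T(e)$
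be the number of vertices whose route uses $e$. The proofs of the following
two theorems are in Section~\ref{proofs:steiner}.

\begin{theorem}
\label{thm:sqrt}
Any arborescence $T$ that minimizes $\sum_e w(e)\sqrt{\lambda_T(e)}$ has
Steiner stretch at most $\sqrt{8n(1+\log_2 n)}$.
\end{theorem}

\begin{theorem}
\label{thm:sqrtlower}
For every large $n$ there is a digraph on $n$ vertices in which every
arborescence has Steiner stretch $\Omega(\sqrt n)$.
\end{theorem}

In particular, $\Walk$ cannot be replaced by $\Opt$ in
Theorem~\ref{thm:main}.

\section{Proofs for Section~\ref{sec:upper}}
\label{proofs:upper}

We repeatedly use the fact that, for a walk $Q$ from $x$ to $u$ and
$0\le j<J$,
\begin{equation}
\label{eq:telescope}
a_j(Q)-b_j(Q)=f_j(u)-f_j(x).
\end{equation}

\begin{LabeledProof}{Lemma~\ref{lem:basic}}
We use downward induction on $j$. The functions $a_{j+1}$ and $b_{j+1}$ are
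nonnegative, so $a_j\ge w>0$. The inequality $a_{j+1}+b_{j+1}\le4a_j$ is
immediate. All ranks lie in $[0,\rho_j]$, the root has rank $\rho_j$, and
$f_j\ge\rank_j$. This gives the bounds on $f_j$. By the triangle
inequality, $f_j(u)\ge f_j(v)-a_j(u,v)$ for every arc $(u,v)$. Hence
$b_j\ge0$, which completes (a).

Suppose that $f_j(u)>\rank_j(u)$. Then $u\neq r$, and the maximum defining
$f_j(u)$ is attained at some $v^*\ne u$. Let $(u,v)$ be the first arc of a
shortest path from $u$ to $v^*$ under $a_j$. Then
\[
f_j(v)\ge\rank_j(v^*)-d_j(v,v^*)=f_j(u)+a_j(u,v),
\]
and equality holds because $b_j\ge0$. So the arc required in
line~\ref{line:choose} exists. On any such arc $b_j$ vanishes and $f_j$
strictly increases.

Now let $(u,v)\in K_j$. Every route of $A_{j+1}$ through $u$ also passes
through $v$, so
\[
f_j(v)\ge\rank_j(v)\ge\rank_j(u)=f_j(u).
\]
This proves (b). The set $A_j$ has one arc leaving each vertex other than
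$r$, and none leaving $r$. On a cycle of $A_j$ the level would be constant,
so the cycle would lie in $K_j\subseteq A_{j+1}$, which is impossible. Thus
$A_j$ is an arborescence.

For (c), the root has maximum level, so $b_j(P)\le a_j(P)$
by~\eqref{eq:telescope}. We also have $b_{j+1}(P)\le a_{j+1}(P)\le 2w(P)$,
by induction or by the choice of $a_J$ and $b_J$. Therefore
$a_j(P)\le w(P)+a_{j+1}(P)/2\le 2w(P)$.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:drift}}
Let $Q$ run from $x$ to $u$. Since $a_j-b_j\ge0$ on $K_j$,
equation~\eqref{eq:telescope} gives
\begin{equation}
\label{eq:one}
a_j(Q\setminus K_j)\le b_j(Q\setminus K_j)+f_j(u)-f_j(x).
\end{equation}
Let $j\ge1$, and consider an arc of $Q\setminus K_j$ on which $b_j$ is
positive. By Lemma~\ref{lem:basic}(b), it is not in $A_j$, and hence it is
not in $K_{j-1}$. Since $b_j\le4a_{j-1}$, we obtain
\begin{equation}
\label{eq:two}
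b_j(Q\setminus K_j)\le 4\,a_{j-1}(Q\setminus K_{j-1}).
\end{equation}
We now use upward induction on $j$. Since $Q\subseteq A_0$, we have
$b_0(Q\setminus K_0)=0$. If $b_j(Q\setminus K_j)\le t_j$,
then~\eqref{eq:one} gives $a_j(Q\setminus K_j)\le t_j+\rho_j\le2\rho_j$.
If also $j+1<J$, then~\eqref{eq:two} gives
$b_{j+1}(Q\setminus K_{j+1})\le8\rho_j=t_{j+1}$.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:top}}
By Lemma~\ref{lem:basic}(c), $d_j(x,r)\le2\delta$ for every $j<J$. Hence
\begin{equation}
\label{eq:high}
f_j(x)\ge\rho_j-2\delta .
\end{equation}
Suppose that $t_j\ge\delta$ and that $Q$ has an arc in $K_j$. Let $(u,v)$
be the first one, and let $Q'$ be the part of $Q$ from $x$ to $u$. As
$u\ne r$, the vertex $u$ does not lie on $R_j(r)$. Thus
$f_j(u)=\rank_j(u)\le\rho_j/2$. The path $Q'$ avoids $K_j$, so
Lemma~\ref{lem:drift} and~\eqref{eq:telescope} give
\[
t_j\ge b_j(Q')\ge f_j(x)-f_j(u)\ge\rho_j/2-2t_j .
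\]
This contradicts $\Lambda>6$, and the first claim follows.

Now let $j$ be least with $t_j\ge\delta$. Since $t_0<1\le\delta\le nW$, we
have $1\le j<J$. By~\eqref{eq:one}, \eqref{eq:high} and
Lemma~\ref{lem:drift},
\[
a_{j-1}(Q\setminus K_{j-1})\le t_{j-1}+2\delta\le3\delta .
\]
As $Q$ avoids $K_j$, inequalities~\eqref{eq:one}--\eqref{eq:high} give
$w(Q)\le a_j(Q\setminus K_j)\le 4\cdot3\delta+2\delta=14\delta$.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:ties}}
Let $q=\lceil14e^3\ln n\rceil$ and $\tau=q+1$. We may assume that $n>\tau$.
Fix $x$ and $j$, and condition on the stages executed before stage $j$.
This fixes $d_j$ and all the routes $R_j(y)$. For $y\ne r$, let $E_y$ be
the exponential variable drawn for $y$ at stage $j$, and put
$z_y=E_y-d_j(x,R_j(y))$. The distance is finite because $R_j(y)$ contains
$r$.

Condition further on the set $Y$ of indices of the $q$ largest values
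$z_y$, and on all the remaining values. Let $\theta$ be the largest
remaining value. The variables $z_y$ with $y\in Y$ are now independent,
each conditioned to exceed $\theta$. By memorylessness, each exceeds
$\theta+3t_j$ with probability at least $e^{-3}$. So one of them does,
except with probability at most $(1-e^{-3})^q\le n^{-14}$.

Separately, the probability that some $E_y$ exceeds $\rho_j/2$ is at most
$ne^{-\Lambda/2}\le n^{-14}$. If neither exceptional event occurs, then
$\xi_j(y)=E_y$ for all $y\neq r$, and $f_j(x)>\theta+3t_j$. In that case
$N_j(x)\subseteq Y\cup\{r\}$.

Each arc makes $O(\log n)$ stages relevant. A union bound over the
$O(n^3\log n)$ pairs of a vertex and a relevant stage proves the lemma.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:supply}}
We place \emph{checkpoints} along $P$. The first vertex is a checkpoint.
Each further checkpoint is the first position at which the $b_k$-length of
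$P$ since the previous checkpoint exceeds $t_k$. Since $b_k(P)\le2\ell$ and
$t_k<\ell$, there are at most $1+2\ell/t_k\le3\ell/t_k$ checkpoints. Every
vertex of $P$ can be reached from a checkpoint by a walk of $b_k$-length at
most $t_k$.

Let $e=(u,v)\in Z_k$. There are a checkpoint $s$ and a walk $Q$ from $s$ to
$u$ with $b_k(Q)\le3t_k$. Since $e\in K_k$, there is a vertex $y$ such that
$u$ lies on $R_k(y)$ and $\xi_k(y)=\rank_k(u)=f_k(u)$. The arc $e$ lies on
$R_k(y)$, as it is the arc leaving $u$ in $A_{k+1}$. Moreover,
\[
\gap_k(s,y)\le f_k(s)-f_k(u)+a_k(Q)=b_k(Q)\le3t_k ,
\]
so $y\in N_k(s)$. Assign $e$ to the pair $(s,y)$. At most $3\tau\ell/t_k$
pairs are used.

We next locate $e$ on $R_k(y)$. By~\eqref{eq:telescope},
$a_k(Q)\le3t_k+\rho_k\le2\rho_k$. Applying~\eqref{eq:telescope} at stage
$k+1\le J-1$, we get
\begin{equation}
\label{eq:window}
|f_{k+1}(u)-f_{k+1}(s)|\le a_{k+1}(Q)+b_{k+1}(Q)\le4a_k(Q)\le8\rho_k .
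\end{equation}

Fix a pair $(s,y)$, and list the arcs assigned to it in their order along
$R_k(y)$. This route lies in $A_{k+1}$, so $f_{k+1}$ does not decrease
along it. Each listed arc $e$ is in $A_{k+1}\setminus K_{k+1}$, so it
raises $f_{k+1}$ by exactly $a_{k+1}(e)$. By~\eqref{eq:window}, the values
of $f_{k+1}$ at the tails of the first and last listed arcs differ by at
most $16\rho_k$. Hence all listed arcs but the last have total credit at
most $16\rho_k$. The last has credit at most $t_k\le\rho_k$. Summing over
the pairs gives
\[
\mu_k(Z_k)\le17\rho_k\cdot3\tau\ell/t_k=51\Lambda\tau\ell .
\]
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:demand}}
The first vertex of $Q$ is within distance $\ell\le t_{k^*}$ of $r$. By
Lemma~\ref{lem:top}, $Q$ avoids $K_{k^*}$ and
$w(Q)\le14t_{k^*}<3\rho_{k^*}$. Thus $j<k^*$. By Lemma~\ref{lem:drift},
\[
a_j(Q\cap K_j)\ge w(Q)-w(Q\setminus K_j)\ge3\rho_j-2\rho_j\ge t_j .
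\]
Go through the arcs of $Q\cap K_j$ in order, and stop as soon as their
total $a_j$-length is at least $t_j$. Let $F$ be the set of arcs taken.

Fix $e\in F$, and let $Q_e$ be the part of $Q$ before $e$. Then
$b_j(Q_e\cap K_j)\le a_j(Q_e\cap K_j)<t_j$. Together with
Lemma~\ref{lem:drift}, this gives $b_j(Q_e)\le2t_j$.
By~\eqref{eq:telescope}, $a_j(Q_e)\le2t_j+\rho_j\le2\rho_j$. For
$j<k<k^*$, repeated use of Lemma~\ref{lem:basic}(a) yields
\[
b_k(Q_e)\le4^{k-j}a_j(Q_e)\le4^{k-j-1}t_{j+1}\le t_k .
\]
So $b_k(Q_e)\le2t_k$ for all $j\le k<k^*$.

The arc $e$ lies in $K_j$ but not in $K_{k^*}$. Hence there is an index $k$
with $j\le k<k^*$ such that $e$ lies in all of $K_j,\dots,K_k$ but not in
$K_{k+1}$. The path $Q_e$ shows that $e\in Z_k$.

It remains to bound the credit of $e$. For $j\le i\le k$ we have
$e\in A_{i+1}$. Thus $b_{i+1}(e)\le a_{i+1}(e)$, and so
$a_i(e)\le w(e)+a_{i+1}(e)/2$. Since $w(e)\le a_{k+1}(e)$, downward
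induction on $i$ gives $a_j(e)\le2a_{k+1}(e)$. Consequently
\[
\mu_k(e)\ge\tfrac12\min\{a_j(e),t_j\}.
\]
As $a_j(F)\ge t_j$, these credits add up to at least $t_j/2$ over $e\in F$.
The lemma follows because $w(Q)<3\rho_{j+1}=3\Lambda\gamma t_j$.
\end{LabeledProof}

\begin{LabeledProof}{Theorem~\ref{thm:main}}
There are $J=O(\log(nW))$ stages. In each stage the ranks are subtree
maxima, which take $O(n)$ time to compute. The values $\rho_j-f_j(x)$ are
found by one run of Dijkstra's algorithm on the reversed graph, with
initial labels $\rho_j-\rank_j(v)$. The other steps take $O(m)$ time. This
gives the running time. By Lemma~\ref{lem:basic}, $T$ is an arborescence,
and Lemma~\ref{lem:top} bounds the length of its routes.

Assume from now on that the event of Lemma~\ref{lem:ties} holds. This event
does not depend on the terminal set. Let $X$ be any terminal set, and take
an optimal family of walks for $\Walk(X)$. We may assume that each walk
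starts at a terminal and follows shortest paths between its first visits to
terminals, and then to $r$. Each walk thus has between $1$ and $n^2$ arcs.
The set $T_X$ is contained in the union of the sets $T_{V(P)}$, where $P$
ranges over these walks and $V(P)$ is the vertex set of $P$. So it suffices
to bound $w(T_{V(P)})$ in terms of $\ell=w(P)$ for one such walk.

Order the distinct vertices of $P$ arbitrarily. The \emph{branch} of a
vertex is the set of arcs of its route that lie on no route of an earlier
vertex. Two routes that meet coincide from then on, so each branch is an
initial segment of a route. There are at most $n$ branches, and they
partition $T_{V(P)}$. Those of length less than $\ell/n$ have total length
at most $\ell$.

Apply Lemma~\ref{lem:demand} to each remaining branch. Its index $j$
satisfies $3\Lambda\gamma t_j=3\rho_{j+1}>\ell/n$, so it only uses credit
from stages in
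\[
I=\{k\ge0:\ \ell/(3\Lambda\gamma n)<t_k<\ell\}.
\]
We have $|I|\le1+\log_\gamma(3\Lambda\gamma n)=O(\log n/\log\log n)$. The
longest arc $e$ of $P$ satisfies $w(e)\le\ell\le n^2w(e)$, so all stages in
$I$ are relevant. The branches are arc-disjoint, so no credit is used
twice. By Lemma~\ref{lem:supply},
\[
w(T_{V(P)})\le\ell+6\Lambda\gamma\sum_{k\in I}\mu_k(Z_k)
\le\bigl(1+306\,\Lambda^2\gamma\,\tau\,|I|\bigr)\,\ell
=O\!\left(\frac{\log^5 n}{\log\log n}\right)\ell .
\]
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:lower}}
\label{proofs:lower}

\begin{LabeledProof}{Lemma~\ref{lem:size}}
An arc between states either increases the depth or passes to a proper
subset. Hence $G_d$ is acyclic. For each leaf $z$ the set $\{z\}$ is a
state, since its span has $d+1$ nodes. So every state reaches $r$ through
any leaf below it.

A state is the set of deepest nodes of its span, and the span is a subtree
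that contains the root of $\Gamma$. List the nodes of the span in
breadth-first order, and write three bits for each to say which of its
children are present. Pad the result with zeros to $18d$ bits. This string
determines the state, so there are at most $2^{18d}$ states.
\end{LabeledProof}

\begin{LabeledProof}{Lemma~\ref{lem:adversary}}
Call a state $S$ \emph{compact} if $|S|=d$ and $|\spn(S)|\le3d$. Let
$i_0=\lceil\log_3d\rceil$. The number of nodes of depth less than $i_0$ is
$(3^{i_0}-1)/2<3d/2$. Hence any $d$ nodes of depth $i_0$ form a compact
state, and we start $P$ at such a state. We extend $P$ in rounds. A round
leads from a compact state $S$ of depth $i<d$ to a compact state of depth
$i+1$, as follows.
\begin{enumerate}
\item Move to the set of all $3d$ children of nodes of $S$. Its span has at
most $6d$ nodes, so it is a state, as is each of its nonempty subsets.

\item Repeat the following $d$ times. The path chosen for the current state
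ends with an exit arc $(\{z\},r)$, where $z$ descends from a unique node
$s$ of the current state. \emph{Record} this exit arc, and move to the
state obtained by deleting $s$.

\item The current state has $2d$ nodes, and its span has at most $3d+2d$
nodes. Split it into its leftmost $d$ nodes $S_1$ and its rightmost $d$
nodes $S_2$. A node of $\spn(S_1)\cap\spn(S_2)$ is a proper ancestor of the
last node of $S_1$, because the descendants of a node at a given depth form
an interval. There are $i+1\le d$ such ancestors. Therefore
\[
|\spn(S_1)|+|\spn(S_2)|\le5d+d ,
\]
and one of $S_1$ and $S_2$ is compact. Move to that one.
\end{enumerate}
After $d-i_0$ rounds the current state consists of leaves. We finish $P$ by
moving to a single leaf and taking its exit arc.

Once a node $s$ is deleted, no later state has a leaf below it in common
with $s$. So the $d(d-i_0)$ recorded exit arcs are distinct. The path $P$
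has at most $d(d+2)+1=M$ arcs of length $1$, and one exit arc. Its length
is thus at most $2M$.
\end{LabeledProof}

\begin{LabeledProof}{Theorem~\ref{thm:lower}}
Take the largest $d$ with $2^{18d}+1\le n$, so that $d=\Theta(\log n)$. Pad
$G_d$ to $n$ vertices, giving each new vertex a single arc to $r$. Let $X$
be the set of states on the path $P$ of Lemma~\ref{lem:adversary}. Then
$\Walk(X)\le2M$, while the union of the paths chosen for $X$ has length at
least $d(d-\lceil\log_3d\rceil)M=\Omega(\log^2n)\cdot M$.
\end{LabeledProof}

\section{Proofs for Section~\ref{sec:steiner}}
\label{proofs:steiner}

\begin{LabeledProof}{Theorem~\ref{thm:sqrt}}
Consider the nonnegative flows $\varphi$ that send one unit from each
vertex other than $r$ to $r$, and put
$\Phi(\varphi)=\sum_ew(e)\sqrt{\varphi(e)}$. We first recall the classical
argument~\cite{Zangwill} that $\lambda=\lambda_T$ minimizes $\Phi$ over all
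these flows. The support of an extreme flow is a forest when directions are
ignored, and it has an arc leaving each vertex other than $r$. So it is an
arborescence. Every flow is a convex combination of extreme flows plus a
nonnegative circulation. As $\Phi$ is concave and nondecreasing, the claim
follows.

Fix a terminal set $X$, and let $H$ be an optimal set of arcs for
$\Opt(X)$. For $Y\subseteq X$, let $\lambda_Y(e)$ be the number of vertices
of $Y$ whose route in $T$ uses $e$. Reroute the units of flow that start in
$Y$ along paths of $H$. The new flow on an arc $e$ is at most
$\lambda(e)-\lambda_Y(e)+|Y|$ if $e\in H$, and it equals
$\lambda(e)-\lambda_Y(e)$ otherwise. The square root is subadditive, and
for $e\in T$ we have
\[
\sqrt{\lambda(e)-\lambda_Y(e)}\le
\sqrt{\lambda(e)}-\frac{\lambda_Y(e)}{2\sqrt{\lambda(e)}} .
\]
Since the rerouting cannot decrease $\Phi$, it follows that
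\begin{equation}
\label{eq:local}
\sum_{e\in T}w(e)\frac{\lambda_Y(e)}{\sqrt{\lambda(e)}}
\le2\sqrt{|Y|}\;\Opt(X).
\end{equation}

We choose the sets $Y$ as follows. For each vertex $v$, let $u$ be the
first vertex of $T_X$ on the route of $v$. Assign $v$ to a terminal whose
route passes through $u$, and assign each terminal to itself. Let
$p(x)\ge1$ be the number of vertices assigned to $x$, so that
$\sum_{x\in X}p(x)=n$. For $0\le i\le\log_2n$, let
$Y_i=\{x\in X:2^i\le p(x)<2^{i+1}\}$.

Let $e\in T_X$. If the route of $v$ uses $e$, then it meets $T_X$ no later
than the tail of $e$. So $v$ is assigned to a terminal whose route uses
$e$. As the numbers $\lambda_{Y_i}(e)$ are nonnegative integers,
\[
\lambda(e)\le\sum_i2^{i+1}\lambda_{Y_i}(e)
\le2\Bigl(\sum_i2^{i/2}\lambda_{Y_i}(e)\Bigr)^2 .
\]
Combining this with~\eqref{eq:local} and the Cauchy--Schwarz inequality, we
obtain
\begin{align*}
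w(T_X)&\le\sqrt2\sum_i2^{i/2}\sum_{e\in T_X}w(e)
\frac{\lambda_{Y_i}(e)}{\sqrt{\lambda(e)}}\\
&\le\sqrt8\;\Opt(X)\sum_i\sqrt{2^i|Y_i|}
\;\le\;\sqrt{8n(1+\log_2n)}\;\Opt(X).
\end{align*}
\end{LabeledProof}

\begin{LabeledProof}{Theorem~\ref{thm:sqrtlower}}
Let $q=\Theta(\sqrt n)$ be a prime with $2q^2+1\le n$. The vertices are the
root, the $q^2$ points of the plane $\mathbb{F}_q^2$, and its $q^2$
non-vertical lines. Pad the graph to $n$ vertices as before. Each point has
an arc of length $1$ to each of these lines that contains it. Each line has
an arc of length $q$ to $r$.

An arborescence $T$ assigns a line to each point. At most $q^2(q-1)$
ordered pairs of distinct points are assigned the same line, and each pair
lies on only one line. So some non-vertical line contains at most $q-1$
such pairs. Let $X$ be its set of points, and let $n_1,\dots,n_h$ be the
sizes of the classes into which the assignment divides $X$. Then
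$\sum_in_i=q$ and $\sum_in_i^2\le2q-1$. By the Cauchy--Schwarz inequality,
$h>q/2$. Thus $w(T_X)>q^2/2$, while $\Opt(X)\le2q$.
\end{LabeledProof}

\section{Conclusions}

Polylogarithmic universal guarantees do not require symmetric distances or
a hierarchy of clusters. When the competitor is a family of walks, they
hold in every digraph, and a short sequence of randomized shortest path
computations achieves them. When the competitor is a directed Steiner tree,
the best stretch is $n^{1/2+o(1)}$.

We have not determined the optimal walk stretch, which lies between
$\Omega(\log^2n)$ and $O(\log^5n/\log\log n)$. We conjecture that the lower
bound is tight. A proof would also give spanning trees of stretch
$O(\log^2n)$ in undirected graphs, matching the metric bound
of~\cite{GHR}. Our analysis exceeds this target by the factor
$\Lambda\gamma$ in Lemma~\ref{lem:demand} and by the number of stages that
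supply credit. For Steiner stretch, it remains open whether the factor
$\sqrt{\log n}$ is needed, and whether the bound of
Theorem~\ref{thm:sqrt} can be attained in polynomial time.

\end{document}
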